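# Stability of continuous-time switched linear systems is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a continuous-time switched linear system with rational matrices is stable under arbitrary switching. The problem is Σ₁-complete in dimension 8, even when the Euclidean norm is a common weak Lyapunov function. It is also Σ₁-complete for two Metzler matrices of one fixed size. The best previous lower bound was NP-hardness, with both the dimension and the number of matrices growing. The proof uses the equivalence between stability and observability due to Balde, Jouan and Naciri: we design systems whose unobservable motions are the infinite runs of a Turing machine.

## 1. Introduction

Let $B_1,\dots,B_m$ be real $d\times d$ matrices. A *law* is a measurable map $u$ from $[0,\infty)$ to the simplex $\{u_j\ge0,\ \sum u_j=1\}$. Consider

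$$\dot x=B_{u(t)}x,\qquad B_u=\sum_j u_jB_j .$$

The family is *stable* if there are $C,\kappa>0$ with $|x(t)|\le Ce^{-\kappa t}|x(0)|$ for all laws and solutions. It is *bounded* if this holds with $\kappa=0$. Allowing only piecewise constant switching among the $B_j$ gives the same notions, and stability is equivalent to global uniform asymptotic stability [11, 17].

Finding a test for stability is a basic problem of switched and robust control [17]. We show that no algorithmic test exists.

### Previous results

Gurvits and Olshevsky [6] proved that stability is NP-hard, even when $B_j+B_j^T\le0$. In their reduction both $m$ and $d$ grow. This is the bound recorded in the survey [19]. To my knowledge it has not been improved, and decidability has remained open.

Undecidability is known for several neighbouring problems:

- boundedness of discrete-time switched linear systems (Blondel and Tsitsiklis [4]);
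- stability and mortality of piecewise affine maps (Blondel et al. [3]);
- Lyapunov stability of polynomial vector fields (Korda [9]);
- asymptotic stability of homogeneous polynomial vector fields of odd degree at least 3 (Shevchenko, Liu and Liu [16]).

None of these concerns asymptotic stability of switched *linear* systems.

### New results

A set is Σ₁-complete if it is recursively enumerable and the halting problem many-one reduces to it. A matrix is *Metzler* if its off-diagonal entries are nonnegative.

**Theorem A.** *Stability of finite families of rational $8\times8$ matrices is Σ₁-complete. Hardness holds already for families in which every convex combination is Hurwitz and*
$$B_j+B_j^T=\operatorname{diag}(0,0,0,0,-2,-2,-2,-2)\quad\text{for all }j.$$

**Theorem B.** *There is an integer $d$ such that stability of pairs of integer $d\times d$ Metzler matrices is Σ₁-complete. Hardness holds already for bounded pairs in which every convex combination is Hurwitz.*

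**Corollary C.** *Let $d$ be as in Theorem B.*

1. *Both problems remain undecidable under the promise that all solutions tend to zero under every periodic law.*
2. *Boundedness of pairs of integer $2d\times2d$ Metzler matrices is undecidable.*
3. *No computable function of $H$ bounds the least degree of a homogeneous polynomial Lyapunov function for all stable integer $d\times d$ pairs with entries in $[-H,H]$.*

The discrete-time analogue of the restricted problem in Theorem A is decidable. Lagarias and Wang [10] showed that if finitely many Euclidean contractions have joint spectral radius 1, then a product of effectively bounded length has spectral radius 1.

Stability under periodic laws implies stability in dimension at most 3 [5], but not in dimension 4 [14]. Corollary C(1) shows that no algorithm can close the gap between the two properties.

### Method

Balde, Jouan and Naciri [2] showed that, given a common weak quadratic Lyapunov function, stability is equivalent to observability of a smaller bilinear system $\dot x=A_ux$ with output $C_ux$. They used this to obtain sufficient conditions for stability.

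We use the equivalence to build hard instances. The equation $C_ux=0$ can force the law to copy the state, so that the zero-output motions obey a nonlinear equation of our choice. Sections 3 and 4 prove Theorem A in this way. Sections 5–7 prove Theorem B by the same principle, with a nonquadratic weak Lyapunov function.

### Results used

**(F1) Compactness** [18, Theorem 1, p. 57]. For a switched linear or affine system, every sequence of laws and bounded initial states has a subsequence along which the laws converge weak-∗ to a law and the solutions converge locally uniformly to a solution for that law.

**(F2) Converse Lyapunov theorem** [11]. A finite family is stable if and only if there is a homogeneous polynomial $V$ with $V(x)>0$ and $\nabla V(x)\cdot B_jx<0$ for all $x\ne0$ and all $j$.

**(F3) Immortality** (Kari and Ollinger [8], extending Hooper [7]). A Turing machine is *immortal* if it runs forever from some configuration, with arbitrary state and arbitrary infinite tape. Otherwise it is *mortal*. The halting problem many-one reduces to mortality of reversible machines, that is, deterministic machines whose step map is injective.

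For each degree, the existence of $V$ in (F2) is decidable by Tarski's theorem. Hence stability is recursively enumerable, and only hardness remains to be proved.

## 2. Rectangle maps

A *rectangle map* $f$ is given by two finite lists $(U_i)$ and $(U_i')$ of closed, nondegenerate, axis-parallel rectangles in $[0,1]^2$ with dyadic corners. The rectangles within each list are pairwise disjoint. On $U_i$, the map $f$ is the bijection onto $U_i'$ that is increasing and affine in each coordinate. Elsewhere it is undefined. We call $f$ *immortal* if all iterates of some point are defined, and *mortal* otherwise.

The following encoding is standard [13, 3].

**Lemma 1.** *The halting problem many-one reduces to mortality of rectangle maps.*

*Proof.* Take a reversible machine. Number its states and tape symbols by distinct integers in $[0,g)$, where $g$ is a power of 2. Write a configuration as $(s\,l_1l_2\dots,\ r_0r_1\dots)$, where $s$ is the state and $r_0$ is the scanned symbol. A step replaces a pair of prefixes $(sl,r)$ by $(s'l,r')$, $(s'r'l,\varnothing)$ or $(s',lr')$.

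For a letter $a$, put $\phi_a(x)=(2a+x)/(2g)$. For a word $w=a_1\dots a_p$, put $\phi_w=\phi_{a_1}\circ\dots\circ\phi_{a_p}$ and $I_w=\phi_w([0,1])$. Two such intervals meet only if one word is a prefix of the other.

To each replacement $(v,w)\to(v',w')$ associate the rectangles $I_v\times I_w$ and $I_{v'}\times I_{w'}$. The sources are disjoint by determinism. The targets are disjoint because no configuration has two predecessors. This defines $f$.

An immortal configuration determines, through nested intervals, a point with an infinite orbit.

Conversely, define the *address* of $x\in[0,1]$ as the longest finite or infinite word all of whose finite prefixes $w$ satisfy $x\in I_w$. The address of $\phi_w(x)$ is $w$ followed by the address of $x$. So $f$ acts on addresses by the machine's prefix replacements.

Take a point with an infinite orbit. Cut each of its two addresses before the first letter, other than the initial state, that is not a tape symbol. No replacement ever reads that letter or anything beyond it. Extending any finite strings by tape symbols gives an immortal configuration. Now apply (F3). ∎

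## 3. Prescribing the unobservable motions

Let $A_j$ be skew-symmetric matrices, let $C_j$ be matrices of compatible size, and put

$$B_j=\begin{pmatrix}A_j&-C_j^T\\ C_j&-I\end{pmatrix}.\tag{1}$$

A *silent trajectory* for a law $u$ is a nonzero solution of $\dot x=A_ux$ on $[0,\infty)$ with $C_ux=0$ almost everywhere.

The next lemma is the criterion of [2] in the form we need. The case $A_j=0$ appears in [6].

**Lemma 2.** *The family (1) is stable if and only if no law has a silent trajectory. If a periodic law has no silent trajectory, then all solutions under that law tend to zero.*

*Proof.* For a solution $X=(x,y)$ we have $\frac d{dt}|X|^2=-2|y|^2$. So the nonzero solutions of constant norm are exactly the curves $(x,0)$ with $x$ silent. Their existence excludes stability.

Suppose the family is not stable. Then for each integer $N$ there is a solution with $|X(0)|=1$ and $|X(N)|\ge1-1/N$; otherwise all time-$N$ transition matrices would be uniformly strict contractions. By (F1), a subsequence of these solutions converges to a solution of constant norm 1.

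Finally, the monodromy matrix $M$ of a periodic law has norm at most 1. Suppose it has an eigenvector $v_1+iv_2$ with eigenvalue of modulus 1. Then $|M^Nv_1|^2+|M^Nv_2|^2$ is constant in $N$. Both terms are nonincreasing, so both are constant, and the law has a silent trajectory. ∎

A *polyhedral flow* in $\mathbb R^n$ is a finite family of rational convex polytopes $P_i$, called *cells*, with nonzero directions $w_i\in\mathbb Q^n$, satisfying the following transversality condition:

**(T)** If $\mathcal I$ is a set of at least two indices and $\bigcap_{i\in\mathcal I}P_i\neq\varnothing$, then some affine function $\lambda$ vanishes on this intersection and satisfies $\nabla\lambda\cdot w_i>0$ for all $i\in\mathcal I$.

An *orbit* is a Lipschitz curve $\xi:[0,\infty)\to\mathbb R^n$ such that, for almost every $t$, some $i$ satisfies $\xi(t)\in P_i$ and $\dot\xi(t)=w_i$.

**Proposition 3.** *From a polyhedral flow in $\mathbb R^n$ one can compute a rational family (1), with blocks of size $n+1$, that is stable if and only if the flow has no orbit. Every convex combination of the family is Hurwitz. If the flow has no periodic orbit, then all solutions tend to zero under every periodic law.*

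*Proof.* Translate the cells into the nonnegative orthant. Choose rational affine functions $\ell_1,\dots,\ell_r$ such that each cell is defined by some of the inequalities $\ell_k\ge0$. For $\sigma\in\{\pm1\}^r$, put

$$Q_\sigma=\{\xi:\sigma_k\ell_k(\xi)\ge0\text{ for all }k\},\qquad g_\sigma=\sum_k\sigma_k\nabla\ell_k .$$

Each cell is a union of sets $Q_\sigma$.

A *mode* is a triple $j=(i,\sigma,p)$, where $\varnothing\ne Q_\sigma\subset P_i$ and $p$ is a vertex of $Q_\sigma$. Write $w_j,g_j,p_j$ for the associated $w_i,g_\sigma,p$. For $x=(x_0,\bar x)\in\mathbb R\times\mathbb R^n$, define

$$A_j=\binom{0}{w_j}\binom{1}{p_j}^{T}-\binom{1}{p_j}\binom{0}{w_j}^{T},\qquad
C_jx=\binom{\bar x-x_0p_j}{g_j\cdot(\bar x-x_0p_j)} .$$

*From a silent trajectory to an orbit.* Let $x$ be silent. Then $\bar x=x_0\sum u_jp_j$ almost everywhere. By continuity, $|\bar x|\le|x_0|\max_j|p_j|$ everywhere, so $x_0$ never vanishes. The curve $\xi=\bar x/x_0$ satisfies, almost everywhere,

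$$\xi=\sum_ju_jp_j,\qquad \sum_ju_j\,g_j\cdot(p_j-\xi)=0,\tag{2}$$

$$\dot\xi=\sum_ju_j\big[(1+p_j\cdot\xi)\,w_j+(w_j\cdot\xi)(\xi-p_j)\big].\tag{3}$$

Equations (2) imply

$$\sum_{j,j'}u_ju_{j'}\,(g_j-g_{j'})\cdot(p_j-p_{j'})=0 .$$

If $j,j'$ have sign vectors $\sigma,\sigma'$, then

$$(g_j-g_{j'})\cdot(p_j-p_{j'})=2\sum_{k:\,\sigma_k\ne\sigma'_k}\big(|\ell_k(p_j)|+|\ell_k(p_{j'})|\big)\ge0 .$$

Call $j$ *active* if $u_j>0$. For active $j,j'$ the last sum must vanish, so $p_j\in Q_{\sigma'}$. Let $\mathcal I(t)$ be the set of cell indices of the active modes. We have shown that every active $p_j$, and hence $\xi$, lies in $\bigcap_{i\in\mathcal I(t)}P_i$.

Fix $\mathcal I$ and $\lambda$ as in (T). Almost everywhere on $\{t:\mathcal I(t)=\mathcal I\}$, the Lipschitz function $\lambda\circ\xi$ vanishes, and therefore so does its derivative. But on this set $\lambda(p_j)=\lambda(\xi)=0$ for active $j$, so (3) gives

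$$(\lambda\circ\xi)'=\sum_ju_j(1+p_j\cdot\xi)\,\nabla\lambda\cdot w_j>0 .$$

The set therefore has measure zero. Thus for almost every $t$ only one cell $P_i$ is active, and (2)–(3) become

$$\xi\in P_i,\qquad\dot\xi=(1+|\xi|^2)\,w_i.\tag{4}$$

Since $\xi$ is bounded, a bi-Lipschitz change of time turns it into an orbit. If $u$ is periodic, (2) shows that this orbit is periodic. The law cannot be constant, since then (2) would contradict (4).

*From an orbit to a silent trajectory.* Reparametrize an orbit so that (4) holds. Choose $i(t)$ as in (4) and $\sigma(t)$ with $\xi(t)\in Q_{\sigma(t)}\subset P_{i(t)}$, both measurably. Using fixed triangulations, write $\xi(t)$ measurably as a convex combination of the vertices of $Q_{\sigma(t)}$. The weights define a law.

Solve $\dot x_0=-(w_{i(t)}\cdot\xi)x_0$ with $x_0(0)=1$, and put $\bar x=x_0\xi$. Substitution gives $\dot x=A_ux$ and $C_ux=0$.

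All the assertions now follow from Lemma 2. ∎

## 4. Proof of Theorem A

Simulation of machines by piecewise constant flows in $\mathbb R^3$ goes back to Asarin, Maler and Pnueli [1]. We need condition (T) and control of *all* orbits, so we give a construction.

**Lemma 4.** *From a rectangle map $f$ one can compute a polyhedral flow in $\mathbb R^3$ that has an orbit if and only if $f$ is immortal. If the flow has a periodic orbit, then $f$ has a periodic point.*

*Proof.* Use coordinates $(x,y,\theta)$, and translate $f$ to the square $\Omega=[1,2]\times[0,1]$.

*Tubes.* Write $U_i=I_i\times J_i$ and $U_i'=I_i'\times J_i'$. Choose pairwise disjoint nondegenerate rational closed intervals $\tilde J_i\subset J_i$, and likewise $\tilde I_i\subset I_i'$. Let $U_i^0,\dots,U_i^4$ be the rectangles

$$I_i\times J_i,\quad I_i\times\tilde J_i,\quad\tilde I_i\times\tilde J_i,\quad\tilde I_i\times J_i',\quad I_i'\times J_i' .$$

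For $h=0,1,2,3$, form the *tube*
$$\operatorname{conv}\big(U_i^h\times\{h\}\ \cup\ U_i^{h+1}\times\{h+1\}\big).$$
For fixed $h$ these tubes are disjoint. In the four cases this follows from the disjointness of the $U_i$, the $\tilde J_i$, the $\tilde I_i$ and the $U_i'$, respectively.

Each tube is the product of an interval and a trapezoid. Suppose, say, that the changing coordinate is $x$, and that the trapezoid joins $[a,b]$ at $\theta=0$ to $[a',b']$ at $\theta=1$. Put
$$\lambda=a+\theta(b'-a)-x.$$
Divide the tube into the two cells $\{\lambda\le0\}$ and $\{\lambda\ge0\}$. Give them the directions $(b'-b,1)$ and $(a'-a,1)$, respectively, in the $(x,\theta)$-plane. The derivatives of $\lambda$ along these directions are $b-a>0$ and $b'-a'>0$.

A point entering at $x=a+s(b-a)$ meets $\{\lambda=0\}$ at time $s$ and leaves at $x=a'+s(b'-a')$. Hence passage through the four tubes with index $i$ applies $f|_{U_i}$.

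*Return.* In the $(x,\theta)$-plane consider the broken lines

$$(\rho,4)\to(0,4+\rho)\to(-\rho,4)\to(-\rho,0)\to(0,-\rho)\to(\rho,0),\qquad1\le\rho\le2 .$$

Their five legs sweep out five convex quadrilaterals. Take the products of these with $y\in[0,1]$ as cells, with directions $(-1,1)$, $(-1,-1)$, $(0,-1)$, $(1,-1)$, $(1,1)$. They carry $\Omega\times\{4\}$ to $\Omega\times\{0\}$ without changing $(x,y)$.

*Verification.* The four slabs $\Omega\times[h,h+1]$ and the five return cells form a cycle of nine chambers. Only consecutive chambers meet. They meet in a rectangle, which we call a *gate*, lying in a plane $\theta=\text{const}$ or $x=0$. All directions in the two chambers cross that plane in the forward sense. Two cells in the same chamber meet only if they are the halves of one tube. This proves (T).

An orbit can cross a gate only forwards and at an isolated time. Within a chamber $\dot\theta$ is constantly $1$ or constantly $-1$, so the orbit reaches the next gate in bounded time. Within a slab it stays in one tube. There $\lambda$ increases strictly, so the orbit follows the broken line described above.

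Thus every orbit returns to $\Omega\times\{0\}$ infinitely often, and successive returns are related by $f$. Conversely, an infinite orbit of $f$ gives an orbit of the flow. ∎

Lemma 1, Lemma 4 and Proposition 3 with $n=3$ prove Theorem A. ∎

## 5. One fixed polynomial relation

In Theorem A the machine is stored in an unbounded list of matrices. To prove Theorem B, we first store it in two rational numbers.

Given a polynomial $R(q,a,b)$, with $q\in\mathbb R^2$ and $a,b\in\mathbb R^k$, a *$q$-path* is an infinite sequence $a_0,a_1,\dots\in\mathbb R^k$ with $R(q,a_j,a_{j+1})=0$ for all $j$.

**Lemma 5.** *There are an integer $k$, a rational polynomial $R$, and a computable map $f\mapsto q_f\in\mathbb Q^2$ on rectangle maps with the following properties.*

- *If $f$ is immortal, there is a $q_f$-path in $[0,1]^k$.*
- *If there is a $q_f$-path, then $f$ is immortal.*
- *If there is a periodic $q_f$-path, then $f$ has a periodic point.*

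*Proof.* Use registers $x,y,c_1,\dots,c_8,\beta,\pi,\tau$, all required to lie in $[0,1]$. Consider the following 34 instructions, numbered $0,\dots,33$. Each is a relation between old and new values of $x,y,c_1,\dots,c_8,\beta$, and leaves unassigned registers among these unchanged.

- For each $i$, there are four assignments: $c_i:=0$, $c_i:=1$, $c_i:=c_i/2$ and $c_i:=(1+c_i)/2$.
- TRY either does nothing or *fires*. Firing requires $\beta=0$ and
$$(x,y)=\big(c_1+s(c_2-c_1),\ c_3+t(c_4-c_3)\big)$$
for some $s,t\in[0,1]$. It sets $\beta:=1$ and
$$(x,y):=\big(c_5+s(c_6-c_5),\ c_7+t(c_8-c_7)\big).$$
- END requires $\beta=1$ and sets $\beta:=0$.

Given $f$, form a program $e_1\dots e_L$ as follows. For each $i$, load the dyadic endpoints of $U_i$ and $U_i'$ into $c_1,\dots,c_8$ and execute TRY. Finish with END. A complete pass starting with $\beta=0$ fires exactly once, and so applies $f$ to $(x,y)$. Such a pass exists whenever $f(x,y)$ is defined. Put

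$$q_f=(q_1,q_2)=\Big(\sum_{j=1}^L2e_j\,68^{-j},\ \frac1L\Big).$$

With primes denoting new values, a *step* is one of the following:

- a reset: $\tau=1$, $\tau'=0$, $\pi'=q_1$, and all other registers are unchanged;
- execution of an instruction $e$, together with $\pi=(2e+\pi')/68$ and $\tau'=\tau+q_2$.

In the second case $\pi$ determines $e$, because the intervals $[2e/68,(2e+1)/68]$ are disjoint.

Every infinite sequence of steps contains a reset among its first $L+1$ steps. From then on it alternates between a complete pass of the program and a reset. After the first pass $\beta=0$, so each later pass applies $f$. Conversely, an infinite orbit of $f$ gives an infinite sequence of steps.

It remains to express a step by one equation. Replace each condition $v\in[0,1]$ by $v(1-v)=z^2$, with a new variable $z$ that can be chosen in $[0,1]$. Express disjunctions by products and conjunctions by sums of squares. Finally, append the auxiliary variables of step $j$ to the register vector $a_j$. The resulting polynomial $R$ does not depend on $f$. ∎

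## 6. One scalar differential equation

Two matrices provide only one scalar control. We therefore encode a whole path in a single function. Splicing solutions of an algebraic differential equation recalls Rubel's construction [15]. Here information must also survive each splice, and spurious bounded solutions must be excluded.

Fix $R$ and $k$ from Lemma 5. Put $n=8k+2$ and $J_ty=(y(t),y'(t),\dots,y^{(n-1)}(t))$.

**Proposition 6.** *There are a rational polynomial $\Psi(q,Y)\ge0$ on $\mathbb R^2\times\mathbb R^n$ and a positive integer $\Lambda$ such that the following hold for every $q$.*

1. *If there is a $q$-path in $[0,1]^k$, then $\Psi(q,J_sy)\equiv0$ has a solution $y\in C^n[0,\infty)$ with $y^{(n)}$ Lipschitz and $\|y^{(j)}\|_{L^\infty}\le\Lambda$ for $0\le j\le n+1$.*
2. *If $y\in C^n[0,\infty)$ solves this equation and $J_sy$ is bounded, then $y$ is nonconstant and there is a $q$-path. If $y$ is periodic, there is a periodic $q$-path.*

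*Proof.* Let $S,T:\mathbb C^n\to\mathbb C^{n-1}$ delete the first and the last coordinate, respectively. Every jet curve $Y(s)=J_sy$ satisfies $TY'=SY$. Let $\iota:\mathbb C^k\to\mathbb C^n$ append zeros, and write $J_t^+y=(J_ty,y^{(n)}(t))$.

We use a dimension count. Let $\mathcal E$ be a complex affine space defined over $\mathbb Q$, and let $\Theta$ be a variety. Suppose every fibre over $\Theta$ of a constructible subset of $\Theta\times\mathcal E$ has codimension greater than $\dim\Theta$ in $\mathcal E$. Then the projection of that subset lies in a proper algebraic subset of $\mathcal E$. Hence some rational point avoids any given finite collection of such projections.

**Step 1: interpolating the data.** Choose a linear map $c=(a,b)\mapsto F_c$ from $\mathbb C^{2k}$ to polynomials of degree less than $3(n+1)$, defined over $\mathbb Q$, such that $J_0^+F_c=(\iota a,0)$, $J_1^+F_c=(\iota b,0)$, and

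$$c\mapsto TJ_tF_c\ \text{ is injective for every }t\in\mathbb C\setminus\{0,1\}.\tag{5}$$

To see that this is possible, fix $t\ne0,1$. By Hermite interpolation, the $(n-1)\times2k$ matrix in (5) can be prescribed freely while keeping the boundary conditions. Failure of injectivity has codimension $n-2k>1$, so the dimension count applies.

For $t\ne0,1$, put $W_t=\{J_tF_c:c\in\mathbb C^{2k}\}$. The map $t\mapsto W_t$ is a rational map from a line to a Grassmannian, so it has limits at $0$ and $1$. Let $\mathcal L$ be the sum of these two limit subspaces. Then $\dim\mathcal L\le4k$. Since $8k<n-1$, we can choose $v\in\mathbb Q^n$ with

$$Sv\notin S\mathcal L+T\mathcal L.\tag{6}$$

**Step 2: a clock.** Choose a monic polynomial $p\in\mathbb Q[t]$ of large degree $D$, with $J_0^+p=J_1^+p=(v,0)$, such that for all distinct $t,\tilde t\in\mathbb C\setminus\{0,1\}$,

$$J_tp-J_{\tilde t}\,p\notin W_t+W_{\tilde t},\tag{7}$$
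$$J_tp-v\notin W_t+\mathcal L,\tag{8}$$
$$SJ_tp\notin SW_t+TW_t.\tag{9}$$

For any $D\ge4(n+1)$, the jets at $t$ and $\tilde t$ can be prescribed freely. The three failures have codimension at least $n-4k>2$, $n-6k>1$ and $n-1-4k>1$, respectively. The dimension count again applies.

We now say how large $D$ must be. Let $F_1,\dots,F_{2k}$ be a rational basis of $\{F_c\}$ with distinct degrees. For $y=p+F_c$, expanding the Wronskian gives

$$\sum_{j=0}^{2k}m_j(t)\,y^{(j)}(t)=\operatorname{Wr}(F_1,\dots,F_{2k},y)(t)=\operatorname{Wr}(F_1,\dots,F_{2k},p)(t).\tag{10}$$

The polynomials $m_j$ do not depend on $p$. Since $F_1,\dots,F_{2k},p$ have distinct degrees, the right side has degree $D+\sum\deg F_i-k(2k+1)$. Take $D$ so large that this exceeds every $\deg m_j$.

**Step 3: the equation.** Put $\Phi(t,c)=J_t(p+F_c)$, and define the complex constructible set

$$X^\circ=\{(t,\Phi(t,c),q):\ t\ne0,1,\ R(q,c)=0\}.$$

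Its Euclidean closure $X$ equals its Zariski closure and is defined over $\mathbb Q$. A point $(t,Y,q)\in X$ is of one of two kinds:

- If $t\ne0,1$, it belongs to $X^\circ$, since by (5) the parameter $c$ depends continuously on $(t,Y)$.
- If $t\in\{0,1\}$, then $Y\in v+\mathcal L$, by the definition of $\mathcal L$.

By (10), on $X$ the coordinate $t$ satisfies a monic equation with coefficients in $\mathbb Q[Y]$. Hence $t$ is bounded when $Y$ is bounded. Moreover, the projection $(t,Y,q)\mapsto(Y,q)$ is finite on $X$, so its image $Z$ is an algebraic set defined over $\mathbb Q$. Let $\Psi$ be the sum of the squares of finitely many rational polynomials defining $Z$.

**Step 4: proof of assertion 1.** Given a path in $[0,1]^k$, put
$$y(j+t)=p(t)+F_{(a_j,a_{j+1})}(t),\qquad 0\le t\le1,\quad j=0,1,\dots$$
The derivatives through order $n$ match at the integers, and $(J_sy,q)\in Z$ for all $s$. Compactness of $[0,1]^{2k+1}$ gives a bound $\Lambda$ independent of $q$ and of the path.

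**Step 5: proof of assertion 2.** Let $Y(s)=J_sy$ and $\Gamma=\{s:Y(s)\in v+\mathcal L\}$. At an accumulation point of the closed set $\Gamma$ we would have $Y'\in\mathcal L$. Then $SY=TY'$ would contradict (6). So $\Gamma$ is locally finite.

For $s\notin\Gamma$, Step 3 gives $t(s)\ne0,1$ and $c(s)$ with
$$Y(s)=\Phi(t(s),c(s)),\qquad R(q,c(s))=0.$$
This pair is unique by (7) and (5). Its complex conjugate has the same properties, so it is real.

The function $t(s)$ is bounded. It is continuous off $\Gamma$: as $s\to s_*\notin\Gamma$, every limit value $t_*$ satisfies $(t_*,Y(s_*),q)\in X$, and so equals $t(s_*)$. By (5), $c(s)$ is continuous as well.

The differential of $T\Phi$ is

$$(\delta t,\delta c)\mapsto\delta t\;S\Phi(t,c)+TJ_tF_{\delta c}.$$

It is injective by (9) and (5). Thus $T\Phi$ has local smooth left inverses, and $(t(s),c(s))$ is $C^1$ off $\Gamma$. The identity $TY'=SY$ now reads

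$$(t'-1)\,S\Phi(t,c)+TJ_tF_{c'}=0.$$

Therefore $t'=1$ and $c'=0$.

Since $t$ is bounded, the components of the complement of $\Gamma$ have bounded length. So $\Gamma$ is an infinite sequence $s_0<s_1<\cdots$. In particular $y$ is not constant, since otherwise $\Gamma$ would be empty or all of $[0,\infty)$.

On $(s_j,s_{j+1})$ the parameter $c=(a_j,b_j)$ is constant. By (8), the limits of $t$ at both ends lie in $\{0,1\}$. Hence $t$ runs from $0$ to $1$, and

$$Y(s_j)=v+\iota a_j,\qquad Y(s_{j+1})=v+\iota b_j .$$

It follows that $b_j=a_{j+1}$, so $(a_j)$ is a $q$-path. If $y$ is periodic, so is the sequence $Y(s_j)$, and hence so is the path. ∎

## 7. Proof of Theorem B

### A scalar-input filter

Put $r=n+1$. For a measurable scalar control $u(t)\in[-1,1]$, consider

$$\dot z_j=-z_j+\tfrac12z_{j+1}\quad(1\le j<r),\qquad\dot z_r=-z_r+\tfrac12u.\tag{11}$$

The cube $[-1,1]^r$ is forward invariant. A *filter trajectory* is a solution in this cube.

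Writing $\partial=d/dt$, system (11) says that $z_j=(2+2\partial)^{j-1}z_1$ and $u=(2+2\partial)^rz_1$. Thus $z_1\in C^n$, and $J_tz_1=Hz(t)$ for a fixed rational matrix $H$. Put $K=4^r\Lambda$. Every $y$ from Proposition 6(1) gives a filter trajectory with $z_1=y/K$.

Given a rectangle map $f$, define

$$E(z)=\varepsilon\,\Psi(q_f,KHz)=\sum_{|\alpha|\le N}c_\alpha z^\alpha,$$

where the rational $\varepsilon>0$ is chosen so that $\sum|c_\alpha|\le\frac1{12}$. The degree bound $N\ge1$ does not depend on $f$. On the cube, $0\le E\le\frac1{12}$. Lemma 5 and Proposition 6 give:

**(∗)** *A filter trajectory with $E(z(t))\equiv0$ exists if and only if $f$ is immortal. Such a trajectory is never constant. If it is periodic, then $f$ has a periodic point.*

### A linear system whose dissipation measures $E$

We use Carleman linearization. Let $\nu(z)=(z^\alpha)_{|\alpha|\le N}$. Along (11) we have $\dot\nu=M_u\nu$, where

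$$(M_u\mu)_\alpha=-|\alpha|\mu_\alpha+\tfrac12\sum_{j<r}\alpha_j\,\mu_{\alpha-e_j+e_{j+1}}+\tfrac12\alpha_r\,u\,\mu_{\alpha-e_r}.$$

Here $e_j$ are the unit multi-indices, and terms with $\alpha_j=0$ are omitted. Row $0$ of $M_u$ is zero. Every other row $\alpha$ has diagonal entry $-|\alpha|$, and its off-diagonal entries have absolute sum at most $|\alpha|/2$.

Let $\mathbf e$ be the coordinate vector of index $\alpha=0$, and put

$$\widehat M_u=M_u-\mathbf e\,c^T .$$

This matrix is affine in $u$. So $\dot\mu=\widehat M_{u(t)}\mu$ is the switched system of the pair $(\widehat M_{-1},\widehat M_{1})$. Below, $\|\cdot\|$ is the maximum norm.

**Lemma 7.** *If $\dot\mu=\widehat M_u\mu$ and $z$ is any filter trajectory for the same control, then*

$$\|\mu(t)\|\le4\,\|\mu(0)\|\exp\Big(-\tfrac12\int_0^tE(z(s))\,ds\Big).\tag{12}$$

*Proof.* Put $\eta=\mu-\mu_0\nu(z)$ and $h=c\cdot\mu=\mu_0E(z)+c\cdot\eta$. Then

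$$\eta_0=0,\qquad\dot\mu_0=-h,\qquad\dot\eta=M_u\eta+h\,(\nu(z)-\mathbf e).$$

We have $\|\nu(z)-\mathbf e\|\le1$ and $|c\cdot\eta|\le\frac1{12}\|\eta\|$. Applying the row estimate at a coordinate where $|\eta_\alpha|$ is largest, we obtain almost everywhere

$$\tfrac d{dt}|\mu_0|\le-E|\mu_0|+\tfrac1{12}\|\eta\|,\qquad
\tfrac d{dt}\|\eta\|\le-\tfrac12\|\eta\|+E|\mu_0|+\tfrac1{12}\|\eta\| .$$

Therefore $V=|\mu_0|+\frac12\|\eta\|$ satisfies

$$\dot V\le-\tfrac12E|\mu_0|-\tfrac18\|\eta\|\le-\tfrac12EV .$$

Since $\frac12\|\mu\|\le V\le2\|\mu\|$, the estimate follows. ∎

In particular, the pair is always bounded.

If $f$ is immortal, take $z$ as in (∗). Then $\mu=\nu(z)$ solves $\dot\mu=\widehat M_u\mu$ and has $\mu_0\equiv1$. So the pair is not stable.

If $f$ is mortal, there are $t_0,\kappa>0$ such that $\int_0^{t_0}E(z)\ge\kappa$ for every filter trajectory. Otherwise there would be trajectories $z^{[j]}$ with $\int_0^jE(z^{[j]})<1/j$, and (F1) would give a limit with $E\equiv0$, contradicting (∗). Time shifts of filter trajectories are filter trajectories, so (12) proves stability.

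A periodic control has a periodic filter trajectory, because its period map sends the cube continuously into itself. A constant control has a constant filter trajectory. By (∗) and (12), all solutions tend to zero under every constant law. If $f$ has no periodic point, the same holds under every periodic law.

### Passing to Metzler matrices

We lift along an invariant polyhedral cone, in the manner of the polyhedral stability criteria of [12]. Let $G$ be the matrix whose columns are all vectors $g$ with $g_0=1$ and $g_\alpha=\pm1$ for $\alpha\ne0$. Its number of columns, $d$, does not depend on $f$. The columns generate the full-dimensional cone

$$\mathcal C=\{\mu:|\mu_\alpha|\le\mu_0\text{ for all }\alpha\}.$$

Let $u=\pm1$, let $g$ be a column of $G$, and put $g'=(\widehat M_u+2NI)g$. The row estimates give

$$g'_0\ge2N-\tfrac1{12},\qquad0\le g_\alpha g'_\alpha\le2N-\tfrac12\quad(\alpha\ne0).$$

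Thus $g'\in\mathcal C$. By linear programming, we can compute entrywise nonnegative rational $d\times d$ matrices $P_\pm$ with $(\widehat M_{\pm1}+2NI)G=GP_\pm$. The matrices $B_\pm=P_\pm-2NI$ are Metzler and satisfy

$$GB_\pm=\widehat M_{\pm1}G .$$

Solutions of the $B$-system starting in the nonnegative orthant stay there. For such a solution $x$, the curve $\mu=Gx$ solves the $\widehat M$-system with the same law, and $\|\mu\|=\mu_0=\sum_i x_i$.

The orthant and $\mathcal C$ span their respective spaces. So the two pairs agree on stability, on boundedness, and on convergence under each given law. Multiplying $B_\pm$ by a common positive denominator only rescales time.

We have computed from $f$ a bounded pair of integer $d\times d$ Metzler matrices, with all convex combinations Hurwitz, that is stable exactly when $f$ is mortal. Lemma 1 completes the proof of Theorem B. ∎

## 8. Proof of Corollary C

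(1) In both reductions the promise holds whenever $f$ has no periodic point. Having a periodic point is a recursively enumerable property, since each finite itinerary gives a rational linear feasibility problem.

Suppose an algorithm were correct on all instances satisfying the promise. Then $f$ would be immortal if and only if it has a periodic point or the algorithm answers "not stable" on the associated family. Immortality would be recursively enumerable, contradicting Lemma 1.

(2) Replace each $B_\pm$ by the Metzler matrix $\begin{pmatrix}B_\pm&I\\0&B_\pm\end{pmatrix}$. A transition matrix $\Phi_u(t)$ is replaced by
$$\begin{pmatrix}\Phi_u(t)&t\,\Phi_u(t)\\0&\Phi_u(t)\end{pmatrix}.$$
If the old pair is stable, the new pair is bounded. If the new pair is bounded, then $\sup_u\|\Phi_u(t)\|<1$ for large $t$, so the old pair is stable.

(3) Such a bound, together with (F2) and Tarski's theorem, would decide the problem in Theorem B. ∎

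## 9. Scope

The number of matrices in Theorem A is unbounded. The dimension in Theorem B is fixed but very large, and I have not computed it. The proofs use the continuum of convex combinations that fast switching makes available in continuous time. They do not settle whether the discrete-time condition "joint spectral radius $<1$" is decidable, nor the case of two matrices whose difference has rank one.
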